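\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{nota}[defn]{Notation}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}

\newcommand{\PU}{\mathrm{PU}}
\newcommand{\HC}[1]{\mathbb H^{#1}_{\mathbb C}}
\newcommand{\HB}[1]{\overline{\mathbb H}{}^{#1}_{\mathbb C}}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}

\title{Uniformizable representations of closed hyperbolic $3$-manifold groups into every cocompact lattice of $\PU(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every cocompact lattice in $\PU(2,1)$ contains the holonomy groups of uniformizable spherical CR structures on closed hyperbolic $3$-manifolds, from infinitely many commensurability classes. These holonomy groups are convex cocompact and their limit sets are Menger curves. They are obtained by perturbing finite-index subgroups of complex reflection groups until they lie in the lattice.
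\end{abstract}

\section{Introduction}

A spherical CR structure on a $3$-manifold is an atlas with values in the sphere $\mathbb S^3=\partial_\infty\HC2$ and with transition maps in $\PU(2,1)$. If $\Delta$ is a torsion-free discrete subgroup of $\PU(2,1)$ with non-empty domain of discontinuity $\Omega\subset\mathbb S^3$, then the \emph{manifold at infinity} $\Delta\backslash\Omega$ carries such a structure, which is called \emph{uniformizable}. A discrete group $\Delta$ is \emph{convex cocompact} when $\Delta\backslash(\HC2\cup\Omega)$ is compact.

Real hyperbolic manifolds are hard to obtain in this way. The first closed example is due to Schwartz \cite{Sch03}. Others come from Dehn surgery \cite{Sch07,Aco} on cusped examples, such as the Whitehead link complement, and Ma and Xie \cite{MX} found one at infinity of a hexagon group constructed by Granier \cite{Gra}. All these groups are given by special matrices, and the constructions leave no freedom to choose a lattice containing them.

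Dashyan \cite{Das} started instead from a lattice, the fundamental group of Hirzebruch's surface $Y_1$. He constructed infinitely many representations of closed hyperbolic $3$-manifold groups into it, and suggested comparing them with the theorem of Kahn and Markovi\'c \cite{KM}. Their limit sets are the whole sphere, so none is uniformizable, and he raised the problem of modifying the construction to obtain uniformizable ones.

The published results of Kahn--Markovi\'c type do not address this problem. They produce, in an arbitrary cocompact lattice, free groups (Bowen \cite{Bow}) and nearly Fuchsian surface groups (Hamenst\"adt \cite{Ham}, Kahn, Labourie and Mozes \cite{KLM}). At infinity of Schottky and Fuchsian groups one finds only connected sums of copies of $\mathbb S^1\times\mathbb S^2$ and circle bundles.\bigskip

We construct uniformizable representations of closed hyperbolic $3$-manifold groups into every cocompact lattice of $\PU(2,1)$. The construction begins, in section \ref{secreflection}, with groups which have nothing to do with the lattice. Let
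$$H_{q,p}=\left<\,a_i,\ i\in\Z/q\Z\ \middle|\ a_i^p=[a_i,a_{i+1}]=1\,\right>$$
and let $\rho_{q,p}:H_{q,p}\to\PU(2,1)$ map the generators to complex reflections of order $p$ about the sides of a regular right-angled $q$-gon lying in a real plane. The following proposition extends to all $q\ge8$ what is proved in \cite{Gra,MX} for the hexagon, by a different argument.

\begin{prop}\label{introorbifold}
For $q\ge8$, the representation $\rho_{q,3}$ is faithful and convex cocompact, and its orbifold at infinity $O_q$ is a closed hyperbolic $3$-orbifold. The orbifolds $O_q$ fall into infinitely many commensurability classes.
\end{prop}

The main step is to move a finite-index subgroup of $H_{q,3}$ into the lattice. The relevant notion is due to Bowen \cite{Bow}.

\begin{defn}\label{defapprox}
Let $H$ be a group with a finite generating set $S$, and let $\Gamma$ be a lattice in a Lie group $G$. A representation $\rho:H\to G$ is \emph{approximable in $\Gamma$} if, for every neighborhood $U$ of $1$ in $G$, there are a finite-index subgroup $H'$ of $H$, a morphism $\rho':H'\to\Gamma$ and a map $F:H\to G$ such that
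$$F(h'h)=\rho'(h')F(h)\quad\textup{and}\quad F(hs)\in F(h)\rho(s)U$$
for all $h'\in H'$, $h\in H$ and $s\in S$.
\end{defn}

Bowen proved that representations of free groups are approximable in every cocompact lattice. In sections \ref{secrounding} and \ref{secmodels} we treat \emph{polygon groups}. Such a group is the quotient of a free product of finite groups $K_i$, $i\in\Z/q\Z$, by the relations $[K_i,K_{i+1}]=1$.

\begin{thm}\label{thmapprox}
Let $H$ be a polygon group with $q\ge8$ and let $\rho:H\to G$ be a representation into a connected Lie group with Lie algebra $\mathfrak g$. Let $\mathfrak z_i$ denote the Lie algebra of the centralizer of $\rho(K_i)$. If
$$\mathfrak z_{-1}+\mathfrak z_0+\mathfrak z_1=\mathfrak g,$$
then $\rho$ is approximable in every cocompact lattice of $G$.
\end{thm}

The group $H_{q,3}$ has no splitting over a cyclic group, even virtually, so it cannot be assembled from pairs of pants. We cut $H$ instead into two virtually free groups, amalgamated along $K_{-1}*K_1$. Bowen's method, which turns invariant measures into finite actions, applies to each of them. The difficulty is to make the two finite actions agree on the amalgamated subgroup. To do so, we round the points of $\Gamma\backslash G$ to a finite set at random, in such a way that the rounding error is independent of the point. The error is then shared between two distant sides of the polygon, by a fixed point argument. The proof uses neither arithmeticity nor mixing.

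Section \ref{secrep} combines these two results.

\begin{thm}\label{thmmain}
Let $\Gamma$ be any cocompact lattice in $\PU(2,1)$. For every $q\ge8$, it contains a torsion-free convex cocompact subgroup, isomorphic to a finite-index subgroup of $H_{q,3}$, whose manifold at infinity is a finite covering space of $O_q$.

In particular, closed hyperbolic $3$-manifolds from infinitely many commensurability classes carry uniformizable spherical CR structures with holonomy in $\Gamma$.
\end{thm}

In other words, every closed complex hyperbolic surface is covered by the interior of a compact manifold whose boundary at infinity is real hyperbolic. This applies to $Y_1$, to the non-arithmetic surfaces and to the fake projective planes. The group-theoretic part of the statement holds in every dimension.

\begin{cor}\label{cormenger}
For $n\ge2$, every cocompact lattice in $\PU(n,1)$ contains a convex cocompact subgroup whose limit set is a Menger curve.
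\end{cor}

The method has some limits. It gives no useful bound on the degree of the covering of $O_q$, it does not show that the manifolds fiber over the circle as those of \cite{Das} do, and it does not apply to non-uniform lattices. Two elementary lemmas, used several times, are proved in the appendix.

\section{A family of complex reflection groups}\label{secreflection}

This section proves proposition \ref{introorbifold}. Throughout, $q\ge8$ and indices are taken modulo $q$.

\subsection{Right-angled polygons and sectors}

Equip $\mathbb C^3$ with the form $\langle x,y\rangle=-x_0\bar y_0+x_1\bar y_1+x_2\bar y_2$. The non-positive lines form the closed ball $\HB2$. The real points of $\HC2$ form a hyperbolic plane $\mathbb H^2_{\mathbb R}$, normalized to have curvature $-1$. They are represented by the real vectors $m$ with $\langle m,m\rangle=-1$ and $m_0>0$.

Consider a regular right-angled $q$-gon in $\mathbb H^2_{\mathbb R}$, with vertices $v_i$ and sides $\sigma_i=[v_{i-1},v_i]$ of length $d$. Let $e_i$ be the outward unit normal vector of $\sigma_i$. By symmetry, $\langle e_i,e_j\rangle$ is an affine function of $\cos(2\pi(j-i)/q)$. It equals $1$ for $j=i$ and $0$ for $j=i+1$, so
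\begin{equation}\label{gram}
\langle e_i,e_j\rangle=1-\frac{1-\cos(2\pi(j-i)/q)}{1-\cos(2\pi/q)}.
\end{equation}
In particular
$$\cosh d=-\langle e_0,e_2\rangle=1+2\cos(2\pi/q)\ge1+\sqrt2.$$
Call $i$ and $j$ \emph{distant} if $j\notin\{i-1,i,i+1\}$. By \eqref{gram}, the lines containing $\sigma_i$ and $\sigma_j$ then have a common perpendicular, of length at least $d$. Its feet lie in $\sigma_i$ and $\sigma_j$. Indeed, if $j=i\pm2$, the perpendicular is a side. Otherwise, the line containing $\sigma_j$ lies between the lines containing $\sigma_{i-1}$ and $\sigma_{i+1}$, so it projects into $\sigma_i$.

The rotation of angle $t$ about the complex line containing $\sigma_i$ is
$$r_i^t:x\longmapsto x+\big(e^{\sqrt{-1}\,t}-1\big)\langle x,e_i\rangle e_i.$$
Rotations with consecutive indices commute, and $\rho_{q,p}$ is defined by $\rho_{q,p}(a_i)=r_i^{2\pi/p}$. For $x\in\HB2$ and $m\in\sigma_i$, set
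$$\zeta_i(x,m)=\frac{\langle x,e_i\rangle}{\langle x,m\rangle}.$$
This number is non-negative when $x$ is in the polygon, and $r_i^t$ multiplies it by $e^{\sqrt{-1}\,t}$. Let $S_\theta$ denote the open sector $\{\zeta\ne0:|\arg\zeta|<\theta\}$.

\begin{lemma}\label{lemsector}
There is $\theta_0<\pi/3$ with the following property. Let $i$ and $j$ be distant, and let $f\in\sigma_i$ and $f'\in\sigma_j$ be the feet of the common perpendicular. If $x\in\HB2$ satisfies $|\langle x,f'\rangle|\le|\langle x,f\rangle|$, then $\zeta_i(x,m)\in S_{\theta_0}$ for all $m\in\sigma_i$.
\end{lemma}

\begin{proof}
By compactness, it suffices to prove that $\zeta_i(x,m)\in S_{\pi/3}$. Write $c=\cosh d$ and $s=\sinh d$, so that $s^2\ge2+2\sqrt2>24/5$. Choose coordinates in which
$$f=(1,0,0),\qquad f'=(\cosh\delta,0,\sinh\delta),\qquad e_i=(0,0,-1),$$
with $\delta\ge d$. Then $m$ is a positive multiple of $(1,\tau,0)$ with $|\tau|\le s/c$. For $x=(1,z_1,z_2)$, the number $\zeta_i(x,m)$ is a positive multiple of $z_2/(1-\tau z_1)$.

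The hypothesis reads $1+|z_2|^2\le2\coth\delta\operatorname{Re}z_2$. It remains true with $d$ in place of $\delta$, which means that $|c-sz_2|\le1$. Put $\alpha=|\arg z_2|$. Then $\alpha<\pi/2$ and $c\sin\alpha\le1$, so $\alpha<\pi/3$. Set
$$A=c\cos\alpha,\qquad B=c\sin\alpha,\qquad\eta=\sqrt{1-B^2}.$$
We have $A^2-\eta^2=s^2$ and $s|z_2|\ge A-\eta$. Hence
$$s^2|z_1|^2\le s^2-(A-\eta)^2=2\eta(A-\eta).$$
Since $2\sqrt3AB\le A^2+3B^2$,
$$(\sqrt3A-B)^2-8\eta(A-\eta)\ \ge\ 2\big((A-2\eta)^2+\eta^2-1\big).$$
The right-hand side is positive. If $A^2>5$, this follows from $(A-2\eta)^2+\eta^2\ge A^2/5$. If $A^2\le5$, then $\eta^2<1/5$ and $A>2$, so that $A-2\eta>1$. Therefore
$$s|z_1|<\tfrac12(\sqrt3A-B)=c\sin(\pi/3-\alpha).$$
It follows that $|\tau z_1|<\sin(\pi/3-\alpha)$, and so $|\arg(1-\tau z_1)|<\pi/3-\alpha$.
\end{proof}

We now let the point $m$ depend on $x$.

\begin{lemma}\label{lemzeta}
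There are continuous functions $\zeta_i:\HB2\to\mathbb C$ and open subsets $N_i$ of $\HB2$ such that:
\begin{enumerate}
\item $\zeta_i(r_i^tx)=e^{\sqrt{-1}\,t}\zeta_i(x)$, the function $\zeta_i$ is non-negative on the polygon, and it vanishes exactly where $\langle x,e_i\rangle=0$;
\item $\zeta_i(x)\in S_{\theta_0}$ for $x\notin N_i$, and $N_i\cap N_j=\emptyset$ when $i$ and $j$ are distant;
\item $\zeta_{i\pm1}(r_i^tx)=\zeta_{i\pm1}(x)$ whenever $x$ and $r_i^tx$ both lie in $N_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_i$ be the compact set of points $x$ such that $\zeta_i(x,m)\notin S_{\theta_0}$ for some $m\in\sigma_i$. With the notation of lemma \ref{lemsector}, $|\langle x,f\rangle|<|\langle x,f'\rangle|$ on $L_i$, and the reverse inequality holds on $L_j$. So $L_i$ and $L_j$ are disjoint. For the pair $i-1$, $i+1$, this shows that
$$\kappa_i(x)=|\langle x,v_{i-1}\rangle|\,/\,|\langle x,v_i\rangle|$$
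is less than $1$ on $L_{i-1}$ and greater than $1$ on $L_{i+1}$.

Take for $N_i$ a small neighborhood of $L_i$. Choose $m_i(x)\in\sigma_i$, a continuous function of $\kappa_i(x)$, equal to $v_{i-1}$ on $N_{i-1}$ and to $v_i$ on $N_{i+1}$. Set $\zeta_i(x)=\zeta_i(x,m_i(x))$. The first property holds because $\kappa_i$ is invariant under $r_i^t$, and the second is clear. On $N_i$ we have $\zeta_{i+1}=\zeta_{i+1}(\cdot,v_i)$ and $\zeta_{i-1}=\zeta_{i-1}(\cdot,v_{i-1})$. These functions are invariant under $r_i^t$, since $e_{i\pm1}$, $v_i$ and $v_{i-1}$ are orthogonal to $e_i$.
\end{proof}

Say that $i$ is \emph{active} at $x$ if $\zeta_i(x)\notin S_{\theta_0}$. At most two indices are active at a point, and they are then consecutive. Lemma \ref{lemzeta} also implies:
\begin{itemize}
\item[$(*)$] if $i$ is active at $x$ and at $r_i^tx$, then the same indices are active at the two points, and $\zeta_j(r_i^tx)=\zeta_j(x)$ for any other active index $j$.
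\end{itemize}

\subsection{The orbifold at infinity}

\begin{prop}\label{propdomain}
For $p=2$ and $p=3$, the representation $\rho_{q,p}$ is faithful and convex cocompact. The singular locus of its orbifold at infinity is a link with isotropy of order $p$. The underlying space and the link are the same, up to homeomorphism, for $p=2$ and $p=3$.
\end{prop}

\begin{proof}
Write $H=H_{q,p}$ and let $H$ act through $\rho_{q,p}$. Consider the compact set
$$D_p=\{x\in\HB2:\zeta_i(x)\in\overline{S_{\pi/p}}\textup{ for all }i\},$$
which contains the polygon. If $x\in D_p$ and $\zeta_i(x)$ lies on the closed ray of argument $-\pi/p$, then $a_ix\in D_p$ by $(*)$. Let $X$ be the quotient of $H\times D_p$ by the equivalence relation generated by $(ha_i,x)\sim(h,a_ix)$ for such $x$ and $i$. Define $\Phi:X\to\HB2$ by $\Phi(h,x)=hx$.

Fix $x\in D_p$ and let $J$ be the set of indices $i$ such that $\zeta_i(x)\in\partial S_{\pi/p}$. These indices are active, so the corresponding generators $a_i$ commute. By $(*)$, the class of $(1,x)$ consists of the pairs $(k^{-1},kx)$, where $k=\prod_{i\in J}a_i^{k_i}$ is such that $e^{2\pi\sqrt{-1}\,k_i/p}\zeta_i(x)\in\partial S_{\pi/p}$ for all $i\in J$. For such a $k$ and for $x'$ near $x$, lemma \ref{lemzeta} gives
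$$\zeta_i(kx')=e^{2\pi\sqrt{-1}\,k_i/p}\zeta_i(x')\quad(i\in J),\qquad\zeta_j(kx')\in S_{\pi/p}\quad(j\notin J).$$
The $p$ rotated copies of $\overline{S_{\pi/p}}$ tile $\mathbb C$. Hence $kx'\in D_p$ for at least one such $k$, and the class of $(k^{-1},kx')$ does not depend on which one. This defines a continuous local inverse of $\Phi$. Thus $\Phi$ is a local homeomorphism. The description of the classes also shows that $X$ is Hausdorff and that $H$ acts properly and cocompactly on it.

The component $X_0$ of $X$ containing the polygon is invariant under $H$, because $a_i$ fixes $\sigma_i$. The center of the polygon has trivial stabilizer. By lemma \ref{lemdev}, $\rho_{q,p}$ is faithful and convex cocompact, and $\Phi$ identifies $X_0$ with $\HC2\cup\Omega$. The quotient $H\backslash X_0$ is the component containing the polygon of the space obtained from $D_p$ by pairing its faces. The singular locus is the image of the zero sets of the $\zeta_i$. These zero sets are disjoint on $\mathbb S^3$, so the singular locus at infinity is a link with isotropy of order $p$.

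Finally, let $\chi:[-\pi/3,\pi/3]\to[-\pi/2,\pi/2]$ be an increasing homeomorphism which is the identity on $[-\theta_0,\theta_0]$. Apply to each $x\in D_3$ the rotations $r_i^{\chi(\varphi_i)-\varphi_i}$, where $\varphi_i=\arg\zeta_i(x)$ and $i$ runs over the active indices with $\zeta_i(x)\ne0$. By $(*)$, this defines a continuous map $D_3\to D_2$, whose inverse is defined in the same way from $\chi^{-1}$. It fixes the polygon, and it respects the sphere $\mathbb S^3$, the zero sets and the face pairings.
\end{proof}

\begin{proof}[Proof of proposition \ref{introorbifold}]
The group $H_{q,2}$ acts on $\mathbb H^2_{\mathbb R}$ as the reflection group of the polygon. Its domain of discontinuity $\mathbb S^3\setminus\partial_\infty\mathbb H^2_{\mathbb R}$ is the unit normal bundle of $\mathbb H^2_{\mathbb R}$. So its orbifold at infinity is Seifert fibered over the polygon, with mirror sides and $q$ corners of order $2$. The underlying space of such an orbifold is $\mathbb S^3$, and its singular link is a Montesinos link with one tangle of denominator $2$ for each corner \cite{Dun}. This is a closed chain $L$ of $q$ unknots, with some number of half twists. The complement of a chain link with at least five components is hyperbolic \cite[Theorem 5.1]{NR}.

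By proposition \ref{propdomain}, $O_q$ is the sphere $\mathbb S^3$ with isotropy of order $3$ along $L$. A closed surface meets $L$ in an even number of points. Hence a $2$-suborbifold with non-negative Euler characteristic is either a sphere with $0$ or $2$ cone points or a torus disjoint from $L$. Since $\mathbb S^3\setminus L$ is hyperbolic, $O_q$ is irreducible and atoroidal. By the orbifold theorem \cite{BP}, it is hyperbolic, Euclidean or Seifert fibered.

In a Seifert fibration, singular circles of order $3$ would be fibers, and $\mathbb S^3\setminus L$ would be Seifert fibered. The limit set of $H_{q,3}$ is its Gromov boundary, a Menger curve \cite{Bou,DO}. It does not separate $\mathbb S^3$, so $\Omega$ is connected and $\pi_1(O_q)$ maps onto $H_{q,3}$. This excludes the Euclidean case. Thus $O_q$ is hyperbolic.

The rotation of order $q$ of the polygon normalizes $H_{q,3}$ and induces an effective action of $\Z/q\Z$ on $O_q$. The quotient $\widehat O_q$ is hyperbolic, by the orbifold theorem \cite{BP,BLP} again. The link $L$ has a diagram with at most $q+1$ twist regions, so the volume of its complement is at most a constant times $q$ \cite{Lac}. Since Dehn filling decreases volume \cite[Chapter 6]{Thu}, the volumes of the $\widehat O_q$ are bounded.

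The group $\pi_1(O_q)$ is generated by elements of order $3$. So the abelianization of $\pi_1(\widehat O_q)$ is finite, and it maps onto $\Z/q\Z$. Hence infinitely many of the $\widehat O_q$ are distinct. A commensurability class contains only finitely many orbifolds of bounded volume, by \cite{Bor} if it is arithmetic and by the discreteness of the commensurator \cite{Mar} otherwise. This proves the last assertion.
\end{proof}

\section{Random rounding in a compact quotient}\label{secrounding}

This section reduces approximability to the construction of finite sets, and describes the way in which $\Gamma\backslash G$ will be discretized.

\begin{nota}
In this section and the next, $\Gamma$ is a cocompact lattice in a connected Lie group $G$ and $Y=\Gamma\backslash G$. Let $\mu$ be the probability measure on $Y$ invariant under right translations. A left-invariant Riemannian metric on $G$ induces a distance $d$ on $Y$. A group with a representation $\rho$ into $G$ acts on $Y$ on the right, and we write $yh$ for $y\rho(h)$.

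As $Y$ is compact, there is a neighborhood of $1$ in $G$ on which all the maps $g\mapsto yg$ are injective. We normalize the Haar measure of $G$ so that these maps preserve the measure. We write $x\sim\lambda$ when the random variable $x$ has law $\lambda$.
\end{nota}

\begin{defn}
Let $\rho:H\to G$ be a representation and $S$ a finite generating set of $H$. An \emph{$\varepsilon$-model} of $\rho$ is a non-empty finite set $Z$ with a right action of $H$, together with a map $f:Z\to Y$ such that $d(f(zs),f(z)s)<\varepsilon$ for all $z\in Z$ and $s\in S$.
\end{defn}

\begin{lemma}[compare {\cite[Section 3]{Bow}}]\label{lemlift}
If $H$ is finitely presented and $\rho$ has $\varepsilon$-models for all $\varepsilon>0$, then $\rho$ is approximable in $\Gamma$.
\end{lemma}

\begin{proof}
For $\varepsilon$ small, there is a unique $u(z,s)$ near $1$ with $f(zs)=f(z)\rho(s)u(z,s)$. Label the edge from $z$ to $zs$ by $\rho(s)u(z,s)$, and the reverse edge by the inverse. The product of the labels along a defining relator is close to $1$ and fixes a point of $Y$, so it is trivial.

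Fix $z_0\in Z$ and write $f(z_0)=\Gamma g_0$. Let $F(h)$ be the product of $g_0$ and of the labels along a path from $z_0$ which spells $h$. This is well defined, and $\Gamma F(h)=f(z_0h)$. Take for $H'$ the stabilizer of $z_0$, and set $\rho'(h')=F(h')g_0^{-1}$.
\end{proof}

In Euclidean space, rounding a point to a randomly translated grid produces an error which is independent of the point. This is the classical technique of dithering \cite{Schu}. The following lemma is a substitute in $Y$, where there is no grid to translate.

\begin{lemma}\label{lemround}
Let $V$ be a finite group with a representation into $G$, and let $\delta>0$. There are a finite free $V$-set $I$, an equivariant map $\ell:I\to Y$, a probability measure $\nu$ on the $\delta$-neighborhood of $1$ in $G$, and a random parameter $\theta$ which determines measurably
\begin{itemize}
\item an equivariant map $p_\theta:I\to Y$ with $d(p_\theta(i),\ell(i))<\delta$ for all $i$,
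\item for each $x\in Y$, a probability $w_\theta(x,\cdot)$ on $I$, with $w_\theta(xv,iv)=w_\theta(x,i)$ for $v\in V$,
\end{itemize}
such that the following holds for every $x\in Y$. If one draws $\theta$ and then $i\sim w_\theta(x,\cdot)$, the point $p_\theta(i)$ has the law of $xn$, where $n\sim\nu$.
\end{lemma}

\begin{proof}
Suppose first that $V$ is trivial. Let $\nu$ have a continuous density $\varphi$ with small compact support and $\varphi(1)>0$. The law of $xn$ has a density $k(x,\cdot)$ with respect to $\mu$, and $k$ is continuous on $Y\times Y$. Choose $r,b,m>0$ such that $k(x,y)\ge b$ when $d(x,y)\le2r$, and such that all balls of radius $r$ have measure at least $m$.

Let $I$ be a finite Borel partition of $Y$. We require of each $Q\in I$ that $0<\mu(Q)\le m/2$, that its diameter is less than $r$ and $\delta$, and that every function $k(x,\cdot)$ varies by at most $bm/2$ on it. Choose $\ell(Q)\in Q$. Let $\theta=(p_Q)_{Q\in I}$ consist of independent points, with $p_Q$ uniform in $Q$, and set $p_\theta(Q)=p_Q$.

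Fix $x$ and put
$$f_Q=\mu(Q)\,k(x,p_Q),\qquad\xi_Q=f_Q-\mathbb E(f_Q).$$
Then $\sum\mathbb E(f_Q)=1$ and $\sum|\xi_Q|\le bm/2$. Let $(a_Q)$ be the probability vector which is proportional to $\mu(Q)$ on the cells meeting the ball $B(x,r)$ and vanishes on the others. We have $a_Q\le\mu(Q)/m\le1/2$ and $f_Q\ge bm\,a_Q$. Define
$$w_\theta(x,Q)=f_Q-a_Q\sum_{Q'\ne Q}\frac{\xi_{Q'}}{1-a_{Q'}}.$$
These numbers are non-negative, and their sum is $\sum f_Q-\sum\xi_Q=1$. For $Q'\neq Q$, the variable $\xi_{Q'}$ has mean zero and is independent of $p_Q$. So the conditional expectation of $w_\theta(x,Q)$ given $p_Q$ is $\mu(Q)k(x,p_Q)$. This means that the selected point has density $k(x,\cdot)$.

In general, perform this construction with a smaller $\delta$ and replace $I$ by $I\times V$. Set
$$\ell(Q,v)=\ell(Q)v,\qquad p_\theta(Q,v)=p_Qv,\qquad w_\theta(x,(Q,v))=\frac{w_\theta(xv^{-1},Q)}{|V|}.$$
The new error is $v^{-1}nv$, with $v$ uniform in $V$.
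\end{proof}

\section{Finite models of polygon groups}\label{secmodels}

This section proves theorem \ref{thmapprox}. The generating set of $H$ is the union of the $K_i$. Write $V_i=K_i\times K_{i+1}$ and
$$P=\langle K_1,\dots,K_{q-1}\rangle,\qquad E=K_{-1}*K_1,\qquad W=K_0\times E,$$
so that $H=P*_EW$. Killing the other factors defines retractions of $P$ and of $W$ onto $E$. We construct a finite $W$-set, then a finite $P$-set lying over it, and finally a finite $H$-set.

\subsection{A random polygon}

\begin{prop}\label{proppolygon}
Let $\varepsilon>0$. There are a finite $W$-set $C$, a $K_0$-equivariant map $\ell:C\to Y$ and random variables $c\in C$ and $y_1,\dots,y_{q-2}\in Y$ with the following properties, where $y_0=y_{q-1}=c$.
\begin{enumerate}
\item The law of $c$ is $W$-invariant, and $y_i\sim\mu$ for $1\le i\le q-2$.
\item For $1\le i\le q-1$, the law of $(y_{i-1},y_i)$ is invariant under the diagonal action of $K_i$.
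\item For $1\le i\le q-2$, the variables $y_{i-1}$ and $y_{i+1}$ are conditionally independent given $y_i$.
\item Almost surely, $d(y_i,\ell(c))<\varepsilon$ for $1\le i\le q-2$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Choice of the scales.} Let $Z_i$ be the centralizer of $\rho(K_i)$. By hypothesis, the product map $Z_1\times Z_0\times Z_{-1}\to G$ is a submersion at the identity. So every $g$ near $1$ can be written
$$g=u_+^{-1}\,\gamma\,u_-,\qquad u_+\in Z_1,\quad\gamma\in Z_0,\quad u_-\in Z_{-1},$$
where the factors depend smoothly on $g$ and are trivial for $g=1$. For $n=(n_+,n_-)\in G^2$, set
$$e(g,n)=u_+^{-1}\,n_+^{-1}\,\gamma\,n_-\,u_-.$$

For $j=3,5$, choose a Euclidean norm on $\mathfrak g$ invariant under $\Ad\rho(K_j)$. Let $B_j\subset B_j'$ be the exponentials of two small closed balls centered at $0$, with distinct radii and with $\vol(B_j')\le\frac32\vol(B_j)$. Let $\lambda_j$ be the uniform probability on $B_j'$. It is invariant under conjugation by $\rho(K_j)$.

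As $n$ tends to $(1,1)$, the maps
\begin{align}
B_5\ni v&\longmapsto u^{-1}e(uv,n)&&(u\in B_3'),\label{mapfive}\\
B_3\ni v&\longmapsto e(vu,n)\,u^{-1}&&(u\in B_5')\label{mapthree}
\end{align}
converge to the identity in the $C^1$ topology, uniformly in $u$. Fix $\delta$ so small that, for $n_\pm$ within $\delta$ of $1$, these maps are injective, have Jacobian at least $3/4$, and take their values in $B_5'$ and $B_3'$ respectively. They then push the uniform probabilities of $B_5$ and $B_3$ to measures bounded above by $2\lambda_5$ and $2\lambda_3$.

Apply lemma \ref{lemround} with this $\delta$ to the groups $V_0$ and $V_{-1}$. The resulting objects are marked with $+$ and $-$ respectively.\medskip

\emph{The set $C$.} Consider the probability measures on $I^+\times I^-$ which are $K_0$-invariant, with $V_0$-invariant first marginal and $V_{-1}$-invariant second marginal. They form a polytope $\Pi$ with rational vertices.

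Let $\pi$ be a vertex, and let $N\geq1$ be an integer such that $N\pi$ is integral. Let $C_\pi$ consist of $N\pi(i^+,i^-)$ numbered copies of each pair $(i^+,i^-)$. It is a free $K_0$-set. The cardinality of the fibers of $C_\pi\to I^+$ is $V_0$-invariant, so there is a $V_0$-set over $I^+$ with fibers of the same cardinalities. By lemma \ref{lemfree}, it is isomorphic to $C_\pi$ as a $K_0$-set over $I^+$. Hence the action of $K_0$ on $C_\pi$ extends to $V_0$, in such a way that $C_\pi\to I^+$ is equivariant. It extends likewise to $V_{-1}$, and therefore to $W=V_{-1}*_{K_0}V_0$.

Let $C$ be the disjoint union of the $C_\pi$, with its projections $i^\pm:C\to I^\pm$, and set $\ell=\ell^+\circ i^+$. By taking convex combinations, we see that every $\pi\in\Pi$ is the image of a $W$-invariant probability $m_\pi$ on $C$. It may be chosen to depend measurably on $\pi$.\medskip

\emph{The two ends.} Let $g\in B_3'B_5'$. Draw $\theta^+$ and $\theta^-$ independently, and define
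$$\pi(i^+,i^-)=\int_Y w^+_{\theta^+}(x,i^+)\,w^-_{\theta^-}(x\gamma,i^-)\,d\mu(x).$$
This measure belongs to $\Pi$, because $\gamma$ commutes with $\rho(K_0)$. Draw $c\sim m_\pi$ and put
$$y^+=p^+_{\theta^+}(i^+(c))\,u_+,\qquad y^-=p^-_{\theta^-}(i^-(c))\,u_-.$$
Let $\mathcal L_g$ be the law of $(c,y^+,y^-)$. Since $u_\pm$ commutes with $\rho(K_{\pm1})$, the following holds, even conditionally on $\theta^\pm$.
\begin{itemize}
\item[(a)] The laws of $c$, of $(c,y^+)$ and of $(c,y^-)$ are invariant under $W$, $K_1$ and $K_{-1}$ respectively.
\end{itemize}
By lemma \ref{lemround}, $(y^+,y^-)$ has the law of $(xn_+u_+,\,x\gamma n_-u_-)$, where $x\sim\mu$ and $n_\pm\sim\nu^\pm$ are independent. Since $\mu$ is invariant, we obtain:
\begin{itemize}
\item[(b)] The pair $(y^+,y^-)$ has the law of $(y,\,y\,e(g,n))$, where $y\sim\mu$ and $n\sim\nu^+\otimes\nu^-$ are independent.
\end{itemize}

\emph{Sharing the error.} For a probability $\alpha$ on $B_3'$, let $M\alpha$ be the law of the value of \eqref{mapfive}, when $u\sim\alpha$, $v$ is uniform in $B_5$, $n\sim\nu^+\otimes\nu^-$, and the three are independent. For a probability $\beta$ on $B_5'$, define $M'\beta$ from \eqref{mapthree} in the same way. By the choice of $\delta$, $M\alpha\le2\lambda_5$ and $M'\beta\le2\lambda_3$. Hence
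$$(\alpha,\beta)\longmapsto(2\lambda_3-M'\beta,\ 2\lambda_5-M\alpha)$$
is an affine map from the convex set of pairs of probabilities on $B_3'$ and $B_5'$ to itself. For the weak-$*$ topology, the set is compact and the map is continuous. So it has a fixed point $(\alpha,\beta)$, which satisfies
\begin{equation}\label{fixed}
\tfrac12(\alpha+M'\beta)=\lambda_3,\qquad\tfrac12(M\alpha+\beta)=\lambda_5.
\end{equation}

Now toss a fair coin.
\begin{itemize}
\item On heads, draw $u_3\sim\alpha$ and, independently, $v$ uniform in $B_5$. Draw $(c,y^+,y^-)\sim\mathcal L_{u_3v}$. Let $u_5$ be the element near $1$ such that $y^-=y^+u_3u_5$.
\item On tails, draw $u_5\sim\beta$ and, independently, $v$ uniform in $B_3$. Draw $(c,y^+,y^-)\sim\mathcal L_{vu_5}$. Let $u_3$ be the element near $1$ such that $y^-=y^+u_3u_5$.
\end{itemize}
By (b), $y^+$ has law $\mu$ and is independent of $(u_3,u_5)$. By \eqref{fixed}, $u_3\sim\lambda_3$ and $u_5\sim\lambda_5$. Set
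$$y_1=y_2=y^+,\qquad y_3=y_4=y^+u_3,\qquad y_5=y_6=\dots=y_{q-2}=y^-.$$

The first property follows from (a) and from the invariance of $\mu$. For $i=1$ and $i=q-1$, the second follows from (a). For $i=3$ and $i=5$, we have $y_i=y_{i-1}u_i$, where $u_i$ is independent of $y_{i-1}$ and its law is invariant under conjugation by $\rho(K_i)$. For the other values of $i$, we have $y_i=y_{i-1}$. So the second property holds in all cases.

Since $q\ge8$, each of $y_1,\dots,y_{q-2}$ is equal to one of its two neighbors, which gives the third property. The fourth holds when the $B_j'$ and $\delta$ are small enough.
\end{proof}

\subsection{From the random polygon to a finite action}

Keep the notation of proposition \ref{proppolygon}, and write $\omega=(y_0,\dots,y_{q-1})$. For $1\le i\le q-2$, choose a finite Borel partition $\mathcal P_i$ of $Y$ into sets of diameter less than $\varepsilon$ which are permuted by $V_i$. The common refinement of the translates of a fine partition will do. The \emph{type} of $\omega$ consists of $c$ and of the cells of the $\mathcal P_i$ containing the $y_i$. Let
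$$T\subset C\times\mathcal P_1\times\dots\times\mathcal P_{q-2}$$
be the finite set of the types which have positive probability.

\begin{prop}\label{proppath}
There are a non-empty finite $P$-set $X$ and a map $t:X\to T$ such that:
\begin{enumerate}
\item the component $X\to\mathcal P_i$ of $t$ is $V_i$-equivariant, for $1\le i\le q-2$;
\item the component $X\to C$ is $E$-equivariant, and the cardinality of its fibers is a $W$-invariant function on $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Call $(y_{i-1},y_i)$ the \emph{$i$-th edge} of $\omega$. Define a law $\Lambda_i$ on families $(\omega(k))_{k\in K_i}$ as follows. Draw a pair $\xi$ with the law of the $i$-th edge. Then draw the $\omega(k)$ independently, each with the law of $\omega$ conditioned on its $i$-th edge being $\xi k$.

For $1\le i\le q-2$, we construct a random family $(\omega(v))_{v\in V_i}$. Draw $y\sim\mu$. For each coset $vK_i$ in $V_i$, fix a representative $v$, draw a pair $\xi$ with the law of the $i$-th edge conditioned on $y_i=yv$, and attach $\xi k$ to the element $vk$. Do the same for the cosets of $K_{i+1}$, with the $(i+1)$-th edge. All these draws are independent given $y$.

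Each $v\in V_i$ now carries two pairs, which form a triple with middle entry $yv$. By the first three properties in proposition \ref{proppolygon}, this triple has the law of $(y_{i-1},y_i,y_{i+1})$. Complete the triples independently, according to the conditional law of $\omega$, to obtain the $\omega(v)$.

We claim that, for every $v\in V_i$,
\begin{equation}\label{panels}
(\omega(vk))_{k\in K_i}\sim\Lambda_i\qquad\textup{and}\qquad(\omega(vk))_{k\in K_{i+1}}\sim\Lambda_{i+1}.
\end{equation}
Indeed, the elements of $vK_i$ lie in distinct cosets of $K_{i+1}$. Given the $i$-th edge $\xi$ attached to $v$, the $\omega(vk)$ are therefore independent. Each has the law of $\omega$ and has $i$-th edge $\xi k$. This is the definition of $\Lambda_i$, and the other case is symmetric.

We now pass from probabilities to integers, as in \cite[Section 2]{Bow}. An \emph{$i$-pattern} is a map $\tau:V_i\to T$ which occurs, with positive probability $n_i(\tau)$, as the family of the types of the $\omega(v)$. Given positive integers $N_i(\tau)$, let $X_i$ be the free $V_i$-set made of $N_i(\tau)$ copies of $V_i$ for each $i$-pattern $\tau$. Let $t:X_i\to T$ be given by $\tau$ on each of these copies. The \emph{$K_j$-profile} of a point $z$ is the family $(t(zk))_{k\in K_j}$. We require that:
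\begin{itemize}
\item for $2\le i\le q-2$, the sets $X_{i-1}$ and $X_i$ have the same number of points with each $K_i$-profile;
\item the number of points of $X_1$ over $c\in C$ is a $W$-invariant function of $c$.
\end{itemize}
These are finitely many homogeneous linear equations in the $N_i(\tau)$, with integer coefficients. By \eqref{panels} and the invariance of the law of $c$, they have the positive real solution $n_i(\tau)/|V_i|$. Hence they have a positive integer solution.

By lemma \ref{lemfree}, there are then $K_i$-equivariant bijections $X_{i-1}\to X_i$ which preserve $t$. Use them to identify $X_1,\dots,X_{q-2}$ with a single set $X$. The groups $K_1,\dots,K_{q-1}$ act on $X$ and consecutive ones commute, so $P$ acts on $X$. The first assertion holds for every $i$-pattern, by construction. The component in $C$ is $K_1$-equivariant in every $1$-pattern and $K_{q-1}$-equivariant in every $(q-2)$-pattern. This gives the second assertion.
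\end{proof}

The last step uses the retractions onto $E$ to make two finite actions match, in the spirit of the work of Haglund and Wise \cite{HW}.

\begin{proof}[Proof of theorem \ref{thmapprox}]
Fix $\varepsilon>0$ and let $X$ be given by proposition \ref{proppath}. Replace $C$ by the image of $X$, which is $W$-invariant. Let $X'$ consist of numbered copies of the points of $C$, as many copies of $c$ as there are points of $X$ over $c$. It is a $W$-set over $C$.

Let $\bar E$ be a finite quotient of $E$ through which $E$ acts on both $X$ and $X'$. The groups $P$ and $W$ act on $\bar E$ by right multiplication, through their retractions onto $E$. So $X\times\bar E$ is a $P$-set and $X'\times\bar E$ is a $W$-set. Restricted to $E$, both are free $\bar E$-sets over $C$, with fibers of the same cardinalities. Identify them by lemma \ref{lemfree}. We obtain a finite set $Z$ on which $H=P*_EW$ acts.

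This set has a map to $T$, whose component $c:Z\to C$ is $W$-equivariant and whose component in $\mathcal P_i$ is $V_i$-equivariant. Put $f(z)=\ell(c(z))$. The map $f$ is $K_0$-equivariant. Any other generator $s$ belongs to some $V_i$ with $1\le i\le q-2$. Let $Q\in\mathcal P_i$ be the cell attached to $z$, so that $Qs$ is the cell attached to $zs$. Types in $T$ have positive probability. By the fourth property in proposition \ref{proppolygon}, $f(z)$ is therefore within $2\varepsilon$ of every point of $Q$, and $f(zs)$ is within $2\varepsilon$ of every point of $Qs$.

Hence $d(f(zs),f(z)s)\le2(1+\kappa)\varepsilon$, where $\kappa$ is a Lipschitz constant for the action of the generators on $Y$. As $\varepsilon$ is arbitrary, lemma \ref{lemlift} applies.
\end{proof}

\section{Uniformizable representations into a lattice}\label{secrep}

It remains to check that an approximation does not change the manifold at infinity. The argument is that of the Ehresmann--Thurston principle, with estimates which do not depend on the index of the subgroup.

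\begin{prop}\label{propstable}
Let $\rho:H\to\PU(n,1)$ be faithful and convex cocompact, with domain of discontinuity $\Omega$. Suppose that $\rho$ is approximable in a lattice $\Gamma$. Then there are a torsion-free subgroup $H'$ of finite index in $H$ and a faithful convex cocompact representation $\rho':H'\to\Gamma$ whose manifold at infinity is diffeomorphic to $\rho(H')\backslash\Omega$.
\end{prop}

\begin{proof}
The group $H$ acts properly and cocompactly on $X=\HC n\cup\Omega$. Choose a smooth function $\psi\ge0$ on $X$, with compact support $L$, such that $\sum_{h\in H}\psi(h^{-1}x)=1$. Let $R$ be the finite set of the $r\in H$ such that $rL$ meets $L$. Let $H'$, $\rho'$ and $F$ be as in definition \ref{defapprox}. By Selberg's lemma we may suppose that $H'$ is torsion-free. If $U$ is small, the elements
$$\epsilon_{h,r}=F(h)^{-1}F(hr)\rho(r)^{-1}\qquad(h\in H,\ r\in R)$$
are uniformly close to $1$. For $x\in L$, the implicit function theorem gives a unique element $g_h(x)$ near $1$ such that
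\begin{equation}\label{bary}
\sum_{r\in R}\psi(r^{-1}x)\,\log\big(g_h(x)^{-1}\epsilon_{h,r}\big)=0.
\end{equation}
The maps $g_h$ are smooth and are uniformly $C^1$-close to the constant $1$. Define $\Phi:X\to\HB n$ by
$$\Phi(hx)=F(h)\,g_h(x)\,x\qquad(h\in H,\ x\in L).$$

To see that $\Phi$ is well defined, suppose that $x=r_0x'$ with $x,x'\in L$. The map $g\mapsto\rho(r_0)^{-1}\epsilon_{h,r_0}^{-1}\,g\,\rho(r_0)$ sends $\epsilon_{h,r_0r}$ to $\epsilon_{hr_0,r}$. Equation \eqref{bary} is preserved by left and right translations, so this map sends $g_h(x)$ to $g_{hr_0}(x')$. It follows that $F(hr_0)g_{hr_0}(x')x'=F(h)g_h(x)x$.

For $h'\in H'$ we have $g_{h'h}=g_h$, so $\Phi$ is $\rho'$-equivariant. The maps $x\mapsto g_h(x)x$ preserve both the open ball and the sphere, and are $C^1$-close to the identity. So $\Phi$ is a local diffeomorphism, and the conclusion follows from lemma \ref{lemdev}.
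\end{proof}

The rotations $r_i^t$ lie in $\mathrm U(2,1)\subset\mathrm U(n,1)$. Thus $\rho_{q,3}$ may be seen as a faithful convex cocompact representation into $\PU(n,1)$, for any $n\ge2$.

\begin{lemma}\label{lemspan}
The representation $\rho_{q,3}:H_{q,3}\to\PU(n,1)$ satisfies $\mathfrak z_{-1}+\mathfrak z_0+\mathfrak z_1=\mathfrak g$.
\end{lemma}

\begin{proof}
It suffices to work in $\mathfrak u(n,1)$, on which the trace form is nondegenerate. The centralizer of $a_i$ is $\mathfrak u(\mathbb Ce_i)\oplus\mathfrak u(e_i^\perp)$. An element $A$ orthogonal to it maps $e_i$ into $e_i^\perp$ and $e_i^\perp$ into $\mathbb Ce_i$. So $A$ has rank at most $2$. If $A\ne0$, then $A(e_i^\perp)\neq0$ because $A$ is skew-adjoint, and the image of $A$ contains $e_i$. By \eqref{gram}, the vectors $e_{-1}$, $e_0$ and $e_1$ are linearly independent. Hence no non-zero element is orthogonal to the three centralizers.
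\end{proof}

\begin{proof}[Proof of theorem \ref{thmmain} and corollary \ref{cormenger}]
Let $\Gamma$ be a cocompact lattice in $\PU(n,1)$ and let $q\ge8$. By lemma \ref{lemspan} and theorem \ref{thmapprox}, $\rho_{q,3}$ is approximable in $\Gamma$. By proposition \ref{propstable}, $\Gamma$ contains a torsion-free convex cocompact subgroup $\Delta$ isomorphic to a finite-index subgroup of $H_{q,3}$. Its limit set is homeomorphic to the boundary of $H_{q,3}$, which is a Menger curve. This proves the corollary.

For $n=2$, the manifold at infinity $M$ of $\Delta$ is a connected finite covering space of $O_q$. By proposition \ref{introorbifold}, it is a closed hyperbolic manifold, and infinitely many commensurability classes occur as $q$ varies. The holonomy of its spherical CR structure is the morphism $\pi_1(M)\to\Delta\subset\Gamma$.
\end{proof}

\section{Appendix}

\subsection{Developing maps into the closed ball}

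\begin{lemma}\label{lemdev}
Let a discrete group $H$ act faithfully, properly and cocompactly on a connected Hausdorff space $X$. Let $\Phi:X\to\HB n$ be a local homeomorphism, equivariant with respect to a representation $\rho:H\to\PU(n,1)$. Then $\rho$ is faithful, discrete and convex cocompact, and $\Phi$ is a homeomorphism onto $\HC n\cup\Omega$, where $\Omega$ is the domain of discontinuity of $\rho(H)$.
\end{lemma}

\begin{proof}
The space $X$ is a manifold with boundary. Its interior $X^\circ=\Phi^{-1}(\HC n)$ is connected and dense. Pull back the complex hyperbolic metric to $X^\circ$.

Near the sphere, hyperbolic balls of radius $1$ have small Euclidean diameter. So every point of $X$, on the boundary or not, has a neighborhood $N$ and a radius $r>0$ such that the balls of radius $r$ centered in $N\cap X^\circ$ are mapped isometrically onto balls of $\HC n$. By cocompactness, $r$ can be chosen uniformly. Hence $X^\circ$ is complete, and $\Phi:X^\circ\to\HC n$ is a covering map, so a bijection. A local homeomorphism on a Hausdorff space which is injective on a dense open set is injective.

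Thus $\rho$ is faithful and discrete. The action on the open set $\Phi(X)$ is proper, so this set contains no limit point. Its image in the connected Hausdorff space $\rho(H)\backslash(\HC n\cup\Omega)$ is open and compact, so it is the whole space.
\end{proof}

\subsection{Free actions of finite groups}

\begin{lemma}\label{lemfree}
Let $K$ be a finite group, and let $X$ and $X'$ be finite free $K$-sets with equivariant maps to a $K$-set $T$. If the fibers of $X$ and $X'$ over each point of $T$ have the same cardinality, then there is an equivariant bijection $X\to X'$ commuting with the maps to $T$.
\end{lemma}

\begin{proof}
Choose a point $t$ in each orbit of $T$. Its stabilizer acts freely on the two fibers over $t$, which have the same cardinality. So there is a bijection between these fibers which commutes with the stabilizer. It extends uniquely to an equivariant bijection over the orbit of $t$.
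\end{proof}

\begin{thebibliography}{99}

\bibitem{Aco} M. Acosta, Spherical CR uniformization of Dehn surgeries of the Whitehead link complement, \emph{Geom. Topol.} 23 (2019).

\bibitem{BLP} M. Boileau, B. Leeb and J. Porti, Geometrization of 3-dimensional orbifolds, \emph{Ann. of Math.} 162 (2005).

\bibitem{BP} M. Boileau and J. Porti, \emph{Geometrization of 3-orbifolds of cyclic type}, Ast\'erisque 272 (2001).

\bibitem{Bor} A. Borel, Commensurability classes and volumes of hyperbolic 3-manifolds, \emph{Ann. Scuola Norm. Sup. Pisa} 8 (1981).

\bibitem{Bou} M. Bourdon, Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow, \emph{Geom. Funct. Anal.} 7 (1997).

\bibitem{Bow} L. Bowen, Free groups in lattices, \emph{Geom. Topol.} 13 (2009).

\bibitem{Das} R. Dashyan, A construction of representations of 3-manifold groups into $\PU(2,1)$ through Lefschetz fibrations, arXiv preprint (2019).

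\bibitem{Dun} W. Dunbar, Geometric orbifolds, \emph{Rev. Mat. Univ. Complut. Madrid} 1 (1988).

\bibitem{DO} J. Dymara and D. Osajda, Boundaries of right-angled hyperbolic buildings, \emph{Fund. Math.} 197 (2007).

\bibitem{Gra} J. Granier, \emph{Groupes discrets en g\'eom\'etrie hyperbolique: aspects effectifs}, PhD thesis, Universit\'e de Fribourg (2015).

\bibitem{HW} F. Haglund and D. Wise, Special cube complexes, \emph{Geom. Funct. Anal.} 17 (2008).

\bibitem{Ham} U. Hamenst\"adt, Incompressible surfaces in rank one locally symmetric spaces, \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem{KLM} J. Kahn, F. Labourie and S. Mozes, Surface groups in uniform lattices of some semi-simple groups, arXiv:1805.10189.

\bibitem{KM} J. Kahn and V. Markovi\'c, Immersing almost geodesic surfaces in a closed hyperbolic three manifold, \emph{Ann. of Math.} 175 (2012).

\bibitem{Lac} M. Lackenby, The volume of hyperbolic alternating link complements, with an appendix by I. Agol and D. Thurston, \emph{Proc. London Math. Soc.} 88 (2004).

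\bibitem{MX} J. Ma and B. Xie, The Menger curve and spherical CR uniformization of a closed hyperbolic 3-orbifold, arXiv:2201.04765.

\bibitem{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer (1991).

\bibitem{NR} W. Neumann and A. Reid, Arithmetic of hyperbolic manifolds, in \emph{Topology '90}, de Gruyter (1992).

\bibitem{Schu} L. Schuchman, Dither signals and their effect on quantization noise, \emph{IEEE Trans. Commun. Technol.} 12 (1964).

\bibitem{Sch03} R. Schwartz, Real hyperbolic on the outside, complex hyperbolic on the inside, \emph{Invent. Math.} 151 (2003).

\bibitem{Sch07} R. Schwartz, \emph{Spherical CR geometry and Dehn surgery}, Ann. of Math. Studies 165 (2007).

\bibitem{Thu} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes (1979).

\end{thebibliography}

\end{document}
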